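\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}

\begin{document}
\title[Equations in braid groups]{A polynomial-time solution to systems of equations in braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every fixed system of equations and inequations over a braid group can be solved in time polynomial in the length of its coefficients. If a solution exists, the algorithm finds one whose length is linear in that of the coefficients.
\end{abstract}
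\maketitle

\section{Introduction}

Dehn's conjugacy problem asks whether the equation $x^{-1}ax=b$ has a solution in a given group. Many other questions have the same form: is $a$ a commutator? Is it a product of three conjugates of $b$? In each case the equations are fixed and their coefficients are the input. This paper treats all such questions in the braid groups $B_n$.

A \emph{system} is a finite list of conditions on words $w$ in two finite sets of letters, the \emph{unknowns} and the \emph{coefficients}. A condition is an equation $w=1$, an inequation $w\neq1$, or a congruence $\vartheta(w)=q$, where $\vartheta$ is a fixed homomorphism from $B_n$ to a finite group. Inequations and congruences are called \emph{side conditions}. An input assigns to the coefficients words in the Artin generators $\sigma_i$, of total length at most $\ell$, where $\ell\geqslant2$.

Garside \cite{Gar} solved the conjugacy problem in $B_n$, and Birman, Gebhardt and Gonz\'alez-Meneses \cite{BGGM} proposed a program for solving it in polynomial time. Calvez and Wiest \cite{CW} obtained a cubic algorithm for $B_4$. They used the linear bound of Masur and Minsky \cite{MM2} on conjugators between pseudo-Anosov classes, which Tao \cite{Tao} extended to all mapping classes. For fixed $n$, the Nielsen--Thurston type can be found in polynomial time \cite{Cal,BW,MSTY}, and polynomial solutions to the conjugacy problem have been announced in connection with the last two works. These methods rest on the dynamics of a single braid, which says little about an equation such as $[x,y]=a$.

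General equations can be solved in free groups \cite{Mak} and in hyperbolic groups \cite{RS,DG}. Polynomial algorithms are known for quadratic equations with a fixed number of unknowns in a free group \cite{Ols}, and for a fixed equation in a free monoid \cite{PS}. For $B_n$ with $n\geqslant4$, we know of no published polynomial algorithm or length bound, even for the commutator equation. We prove both for every system.

\begin{thm}\label{T:main}
For every $n\geqslant2$ and every system $\cE$ over $B_n$, there are a constant $C$ and a deterministic algorithm which decides in time $O(\ell^C)$ whether $\cE$ has a solution for the given coefficients. If it does, the algorithm outputs a solution consisting of words of length at most $C\ell$.
\end{thm}

\begin{coro}\label{C:main}
For fixed $n$ and $d$, the following problems in $B_n$ can be solved in polynomial time, with witnesses of linear length:
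\begin{itemize}
\item[(i)] whether a braid is a product of $d$ commutators;
\item[(ii)] whether a braid is a product of conjugates of $d$ given braids, and in particular whether a braid of exponent sum $d$ is quasipositive;
\item[(iii)] whether two braids lie in the same double coset of the centralizers of two given $d$-tuples;
\item[(iv)] whether two $d$-tuples are simultaneously conjugate.
\end{itemize}
Theorem~\ref{T:main} also holds in every subgroup of finite index of $B_n$, and in $B_n$ modulo its center.
\end{coro}

We claim no novelty for ordinary conjugacy, the case $d=1$ of (iv). The constant $C$ depends on $n$ and $\cE$. It comes from finiteness arguments, as do some finite tables built into the algorithm, and we do not compute it. The system has to be fixed unless $\mathrm P=\mathrm{NP}$: for $n\geqslant3$ the pure braid group retracts onto a free group of rank two, where solving quadratic equations is NP-hard \cite{KLMT}.

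The proof has two parts. The first shows that, seen in the curve graph, a solution can be assembled from boundedly many pieces of the coefficients.

\begin{thm}\label{T:short}
Let $k\geqslant3$, and let $G=B_k/\langle\Delta^2\rangle$ act on the curve graph $X$ of the $k$-punctured disc, with base vertex $o$. For each system of equations over $G$ there is a constant $C$ with the following property. For each coefficient $a$ choose a geodesic from $o$ to $ao$, and form $\widehat X$ from $X$ by joining any two vertices that lie on a common translate of one of these geodesics. If the system has a solution, then it has one in which each unknown moves $o$ by at most $C$ in $\widehat X$.
\end{thm}

The second part is an induction on subsurfaces. Each component of the complement of a multicurve is a disc with holes, a hole being a puncture or an inner boundary curve. The \emph{level} of the multicurve is the largest number of holes of a component; the empty multicurve has level $n$. Let $\cM_r$ be the finite set of images of round multicurves under braids of length at most $r$. A solution is \emph{$(k,r)$-reduced} if for each equation $w=1$ there is a multicurve $\alpha$ of level at most $k$ such that $g^{-1}\alpha\in\cM_r$ for the value $g$ of every prefix of $w$.

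\begin{thm}\label{T:level}
Fix $n,k\geqslant2$, $r\geqslant0$ and a system over $B_n$. There is a polynomial-time algorithm which outputs a solution of length $O(\ell)$ whenever a $(k,r)$-reduced solution exists. The output need not be reduced.
\end{thm}

For $k=2$ this is linear algebra. For $k\geqslant3$ the algorithm has the following outline.

\medskip
\noindent{\bf ALGORITHM:}\\
INPUT: the coefficients of the system.\\
OUTPUT: a solution, provided that a $(k,r)$-reduced solution exists.
\begin{itemize}
\item[(1)] Restrict the coefficients to subsurfaces with $k$ holes. Compute the corresponding geodesics in the curve graph, and a list of braids along them.
\item[(2)] Using the algorithm for level $k-1$, add to the list the braids that make two such geodesics fellow travel.
\item[(3)] Run the algorithm for level $k-1$ on finitely many auxiliary systems, with all choices of coefficients from the list.
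\item[(4)] Substitute the results in the original system, and output any that solves it.
\end{itemize}

Section~\ref{S:pre} collects the facts we need about braids and curves. Section~\ref{S:short} proves Theorem~\ref{T:short}, and Section~\ref{S:main} proves Theorems~\ref{T:level} and~\ref{T:main}.

\section{Prerequisites on braids and curves}\label{S:pre}

A number is called \emph{bounded} if it has a bound depending only on $n$, $k$, $r$, the system, and constants already chosen. The bound never depends on the coefficients or on a solution. A braid or multicurve is bounded if it lies in a finite set depending only on these data. A statement using this word means that any choice of bounds in the hypotheses determines bounds in the conclusion.

\subsection{Two finiteness principles}

\begin{lem}\label{L:select}
Let $\Sigma$ be any set of finite conjunctions of side conditions on words in $y_1,\dots,y_s$. There is a finite subset $\Sigma_0$ such that every tuple in $B_n^s$ which satisfies a member of $\Sigma$ satisfies a member of $\Sigma_0$.
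\end{lem}

\begin{proof}
There are finitely many possibilities for the $\vartheta(y_i)$. Fix one, and discard the members of $\Sigma$ whose congruences fail. The group $B_n$ embeds in some $GL_d(\mathbb C)$ \cite{Big,Kra}. The inequations of each remaining member define a Zariski open subset of $GL_d(\mathbb C)^s$, and any union of such sets equals a finite subunion.
\end{proof}

The second principle holds because an integer matrix has a linear section over its image.

\begin{lem}\label{L:linear}
Let $M$ be an integer matrix of bounded size with bounded entries. If $Mt=v$ has an integer solution, then it has one of norm $O(\|v\|)$.
\end{lem}

\subsection{Multicurves and cabling}\label{S:cable}

For $k\geqslant3$, put $G=B_k/\langle\Delta^2\rangle$, and let $N\subset B_k$ be the group of pure braids of exponent sum zero. It maps isomorphically onto a torsion-free normal subgroup of finite index in $G$, also denoted $N$.

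By a \emph{component} of a multicurve $\alpha$ in the $n$-punctured disc we mean a component of its complement. Identify each subsurface $Y$ of this kind having $k$ holes with the $k$-punctured disc, by making its boundary round and collapsing its holes. A braid $g$ maps $Y$ to $gY$, and so induces an element $g_Y\in G$, with $(gh)_Y=g_{hY}h_Y$.

Cabling gives an embedding $\iota_Y\colon N\to B_n$ with $\iota_Y(u)_Y=u$. Its image $N_Y$ consists of the pure braids supported in $Y$ for which strands in a common hole have linking number zero, and the linking numbers between different holes sum to zero. Hence $gN_Yg^{-1}=N_{gY}$.

Let $T_\alpha$ be the free abelian group generated by the Dehn twists about the curves of $\alpha$ and the boundary of the disc. The group
\[
H_\alpha=T_\alpha\times\prod_Y N_Y,
\]
where $Y$ ranges over the components with at least three holes, has finite index in the stabilizer of $\alpha$. Conjugation by $g$ carries $H_\alpha$ to $H_{g\alpha}$, factor by factor. The $N_Y$-coordinate of $h\in H_\alpha$ is $\iota_Y(h_Y)$.

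Suppose that $\alpha$ is bounded. From a word of length $O(\ell)$ for $h\in H_\alpha$ we obtain in polynomial time words of length $O(\ell)$ for its coordinates: delete strands, correct by a central element, and cable. If $h\in T_\alpha$, its twist exponents are linear functions of its linking numbers, so they are $O(\ell)$.

\subsection{The curve graph}

Let $X$ be the curve graph of the $k$-punctured disc; for $k=3$ this is the Farey graph. Fix a round curve $o$, and call $\|g\|=d(o,go)$ the \emph{displacement} of $g$. The graph $X$ is hyperbolic \cite{MM1}. The action of $G$ is acylindrical: for each $D$ there are $R$ and $M$ such that at most $M$ elements move each of two vertices at distance at least $R$ by at most $D$. See \cite{Bo1}, and \cite{Osin} for the relatively hyperbolic case $k=3$.

A curve $v$ is \emph{short at} $g$ if $g^{-1}v$ is bounded. Several elements \emph{share a short curve} if some curve is short at all of them. An element $u\in N$ is \emph{elliptic} if $1$ and $u$ share a short curve. Equivalently, $u=ey$ with $e,y\in N$, where $e$ is bounded and $y$ fixes a bounded curve.

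\begin{lem}\label{L:prefix}
From a word of length $O(\ell)$ for $c\in B_k$, one can compute in polynomial time a geodesic $o=v_0,\dots,v_d=co$ and words of length $O(\ell)$ for elements $p_0,\dots,p_d\in N$, such that $v_i$ is short at $p_i$ with a bound depending only on $k$.
\end{lem}

\begin{proof}
Let $k\geqslant4$. Bell and Webb compute a tight geodesic between two curves, in normal coordinates, in polynomial time \cite[Theorem 1.3]{BW}. Let $\mathfrak m$ be a marking containing $o$, and let $Y$ be a proper subsurface cut by $v_i$. The terms of a tight geodesic that miss $Y$ are consecutive. Thus all terms before $v_i$, or all terms after it, cut $Y$. The bounded geodesic image theorem \cite{MM2} gives
\[
d_Y(\mathfrak m,v_i)\leqslant d_Y(\mathfrak m,c\mathfrak m)+O(1).
\]
This also holds for the whole disc. The sum of the large right-hand terms is $O(\ell)$, by the distance formula \cite[Theorem 6.12]{MM2}. The sum of the large left-hand terms is comparable to the distance from $\mathfrak m$ to the set of markings containing $v_i$ \cite[Section 3]{BKMM}. Hence some braid of length $O(\ell)$ makes $v_i$ round. After multiplying by a power of $\Delta^2$, we may take it to be positive.

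Cumplido's algorithm \cite[Section 4]{Cum} finds the minimal positive braid making a curve round, one letter at a time, from the coordinates of the curve. It therefore stops after $O(\ell)$ steps. Invert its output, and multiply on the right by a bounded braid and a central braid to obtain $p_i\in N$.

For $k=3$, the normal form of $c$ in $G=\mathbb Z/2*\mathbb Z/3$ gives a path of length $O(\ell)$ in the tree dual to the Farey tessellation. The triangles along this path contain a geodesic from $o$ to $co$, and the prefixes of the normal form give the $p_i$ in the same way.
\end{proof}

If $c\in N$, we can take $p_0=1$ and append $c$ to the list. In particular, an element of $N$ of bounded displacement is a bounded product of elliptic elements. These factors can be computed, and they have length $O(\ell)$.

A \emph{loop in $N$} is a cycle whose vertices are labelled by elements of $N$. An edge from $g$ to $g'$ has \emph{value} $g^{-1}g'$. A \emph{filling} is a simply connected $2$-complex containing the cycle, with the labelling extended to all its vertices. The relation given by the loop is then a formal consequence of the relations given by the cells. The first half of the next proof is the tightening argument behind Webb's isoperimetric inequality for curve complexes \cite{Webb}.

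\begin{lem}\label{L:fill}
A loop in $N$ of bounded length with elliptic edges has a filling by boundedly many triangles, the vertices of each of which share a short curve.
\end{lem}

\begin{proof}
We first show that a loop of length $m$ in $X$ bounds a disc diagram with boundedly many cells, taken from finitely many orbits of loops depending on $m$. In the Farey graph an embedded loop bounds a triangulated polygon without interior vertices, so let $k\geqslant4$. We use induction on $m$, the case $m\leqslant3$ being clear. A loop that is not isometrically embedded splits into two shorter loops.

Consider more generally a cyclic sequence of $m\geqslant4$ nonempty multicurves $V_i$ in which consecutive terms do not cross. Choosing one curve from each term gives a loop, and two choices differ by at most $2m$ triangles. We may stop as soon as some choice is not isometrically embedded. Otherwise each curve of $V_{i-1}$ crosses each curve of $V_{i+1}$, so together they fill a connected proper subsurface $F_i$. If $V_i\neq\partial F_i$, replace $V_i$ by $\partial F_i$, at the cost of two triangles. Afterwards $V_{i-1}$ and $V_{i+1}$ stay inside $F_i$, since a new curve of either misses $\partial F_i$ and crosses the other. Each later replacement at $i$ therefore makes $F_i$ smaller. After boundedly many replacements, $V_i=\partial F_i$ for all $i$.

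Now let $Y$ be a proper subsurface, possibly an annulus. Two terms that miss $Y$ are at distance at most $2$ in the cycle, and if $V_{i-1}$ and $V_{i+1}$ miss $Y$, so does $V_i$. Thus the terms cutting $Y$ are consecutive, and their projections to $Y$ have diameter $O(m)$. Two curves with uniformly bounded subsurface distances have bounded intersection number \cite{CR}. So there are finitely many orbits of such sequences, which proves the claim.

Let $(g_i)$ be the given loop, and let $v_i$ be short at $g_i$ and $g_{i+1}$. Join $v_{i-1}$ to $v_i$ by a path of bounded length whose vertices are short at $g_i$. Fill the resulting loop in $X$ as above. Label each vertex, edge and face of the diagram by an element of $N$ at which all its curves are short. The triangles of the barycentric subdivision then have the required property. Finally, cone the $i$-th boundary path to $g_i$, and add the triangle formed by $g_i$, $g_{i+1}$ and the label of $v_i$.
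\end{proof}

\subsection{Canonical paths}

The group $G$ has a cocompact classifying space for proper actions \cite{Mis}. Let $\Omega$ be the vertex set of its $1$-skeleton. Vertex stabilizers are finite, and the subgraph fixed by any finite subgroup is nonempty and connected. Choose representatives $z_0,z_1,\dots$ of the finitely many orbits. Define $\pi\colon\Omega\to X$ by $\pi(z)=go$, for some $g$ with $z=gz_i$. This map is equivariant up to bounded error.

\begin{lem}\label{L:fixed}
Let $E\subset G$ be a finite subgroup, and let $v$ be a curve such that $Ev$ has bounded diameter. Then $E$ fixes a vertex $z\in\Omega$ with $d(\pi z,v)$ bounded.
\end{lem}

\begin{proof}
The centroid map $G^3\to G$ of \cite{BM} is coarsely Lipschitz and coarsely equivariant, and projects to the centers of triangles in $X$. It is a coarse median \cite{Bo2}, so each identity of median algebras holds for it up to bounded error. The same is true for centers in $X$.

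Consider the Boolean majority function with $|E|$ arguments of weight $2$ and one argument of weight $1$. It is monotone and self-dual, so it is a composition of ternary medians. It is symmetric in its first $|E|$ arguments, and returns their common value when they agree. These identities hold in every median algebra, and $|E|\leqslant[G:N]$.

Choose $g$ with $go$ near $v$, and $g_*$ such that $E$ fixes some $g_*z_i$. Evaluate the above composition at the points $eg$, $e\in E$, and $g_*$. Call the result $h$. Then $ho$ is near $v$, and $E$ moves $h$ a bounded distance in $G$. Thus $h^{-1}Eh$ belongs to a bounded list of finite subgroups, each fixing a chosen vertex $z'$. Take $z=hz'$.
\end{proof}

A \emph{path} in $\Omega$ means any finite sequence of vertices, and a bar denotes reversal.

\begin{prop}\label{P:paths}
Let $F\subset G$ be a symmetric set of bounded cardinality. For each $g\in F$ there is a path $\omega(g)$ from $z_0$ to $gz_0$ with the following properties.
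\begin{itemize}
\item[(i)] The sequence $\pi\omega(g)$ has bounded steps and stays within bounded distance of a geodesic from $o$ to $go$.
\item[(ii)] If $g,h,gh\in F$, then
\[
\omega(g)=P_1C_1\overline{P_2},\qquad g\omega(h)=P_2C_2\overline{P_3},\qquad\omega(gh)=P_1C_3\overline{P_3},
\]
where each $\pi C_i$ has bounded diameter.
\end{itemize}
\end{prop}

\begin{proof}
For $k\geqslant4$ we use the Rips--Sela cylinders, as constructed in the curve graph by Dahmani and Fujiwara \cite[Section 1]{DF}. Given $F$, they assign to each pair of curves, equivariantly and symmetrically, a finite set of curves at bounded Hausdorff distance from a geodesic joining the pair. This set is partitioned into a sequence of \emph{slices} of bounded diameter, consecutive slices being at bounded distance. In each triangle $o,go,gho$ as in (ii), the three sequences of slices agree in pairs along three legs, apart from boundedly many consecutive slices at the center. The slices are the level sets of the number of curves of the cylinder far to the left minus the number far to the right. In particular they advance along the geodesic, up to bounded error.

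Given a slice, take on each side the nearest slice in the sequence that is at distance at least $3$ from it. If both exist, call the union of the three slices a \emph{window}. A window is a finite filling set of curves of bounded diameter, so its stabilizer is finite. By Lemma~\ref{L:fixed}, we can assign to each window, equivariantly, a vertex of $\Omega$ whose projection is near it. Let $\omega(g)$ consist of $z_0$, the vertices assigned to the successive windows, and $gz_0$.

Slices without a window are near $o$ or $go$, which gives (i). Two sides have the same windows along their common leg, until a bounded distance from the center. This gives (ii).

For $k=3$, use as windows the Farey triangles along the path in the dual tree from a fixed triangle containing $o$ to its image under $g$. These paths form exact tripods. Each triangle has a vertex on any geodesic from $o$ to $go$, since Farey edges separate.
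\end{proof}

\section{Proof of Theorem~\ref{T:short}}\label{S:short}

We prove a more precise statement, which keeps track of side conditions. Let $\Gamma$ be a group or a groupoid. A \emph{test} on tuples $(\gamma_i)$ in $\Gamma$ is a conjunction of boundedly many side conditions on products of bounded length. Each factor of such a product is either a constant of $B_n$ or an expression $\phi(\gamma_i)^{\pm1}$, where $\phi\colon\Gamma\to B_n$ is a homomorphism. The constants and the homomorphisms are arbitrary.

\begin{prop}\label{P:short}
Let $g_1,\dots,g_m\in G$ satisfy a list of relations, where $m$ and the total length of the relations are bounded. Declare some indices \emph{frozen}, and define $\widehat X$ using geodesics from $o$ to $g_io$ for the frozen $i$. Suppose that $(1,\dots,1)\in N^m$ passes a given test. Then some $(u_i)\in N^m$ passes the test and has the following properties:
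\begin{itemize}
\item[(i)] $u_i=1$ for frozen $i$;
\item[(ii)] the elements $g_iu_i$ satisfy the same relations;
\item[(iii)] each $g_iu_i$ moves $o$ a bounded distance in $\widehat X$.
\end{itemize}
\end{prop}

Theorem~\ref{T:short} follows by freezing the coefficients. As in \cite{RS,DG}, canonical paths turn the relations into equations between words, twisted by a finite group. Here the alphabet is infinite, and the bounds must not depend on the lengths of the frozen words.

\subsection{Words with symmetries}

Since $N$ acts freely on $\Omega$, the set $\cG=(\Omega\times\Omega)/N$ is a groupoid with the finite object set $\Omega/N$. The finite group $\Theta=(G/N)\times\mathbb Z/2$ acts on it, the second factor by inversion. A \emph{word} is a composable sequence of elements of $\cG$, and its \emph{value} $[W]$ is their product. There is an empty word at each object. The group $\Theta$ acts on words, the second factor also reversing the order. Words are concatenated without cancellation.

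\begin{lem}\label{L:section}
There are a finite $\Theta$-invariant set $A_0\subset\cG$ and a $\Theta$-equivariant map $\nu$ from $\cG$ to the words over $A_0$ such that $[\nu(\gamma)]=\gamma$.
\end{lem}

\begin{proof}
Let $A_0$ consist of the classes of pairs of adjacent vertices. It suffices to join each pair $z\neq z'$ by an edge path that is invariant, up to the appropriate reversal, under the finite stabilizer $E$ of $\{z,z'\}$. If $E$ fixes $z$, take a path fixed by $E$. Otherwise join $z$ to an $E$-fixed vertex by a path $P$ fixed by the stabilizer of $z$ in $E$. Then take $P\,\overline{eP}$, where $e\in E$ exchanges $z$ and $z'$.
\end{proof}

\begin{prop}\label{P:words}
Let boundedly many words $W_i$ satisfy some relations of the forms
\[
W_i=W_jW_l,\qquad W_i=\theta W_j\quad(\theta\in\Theta).
\]
Declare some of them frozen. Let $\cF$ consist of the empty words, the letters occurring in the $\theta W_i$, and all subwords of the $\theta W_i$ with $W_i$ frozen. Suppose that the values $[W_i]$ pass a given test.

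Then there are $\gamma_i\in\cG$, with the same endpoints as the $W_i$, which satisfy the relations in $\cG$, pass the test, and equal $[W_i]$ when $W_i$ is frozen. Each $\gamma_i$ is a bounded product of elements of $A_0$ and values of words in $\cF$.
\end{prop}

The proof occupies the next two subsections. We first allow long periodic words in the products, and then shorten them.

\subsection{Cutting into blocks}

Let $\cL$ consist of $\cF$ and all subwords of the bi-infinite words $u^\infty$, where $u$ is primitive and $u^3\in\cF$. Both $\cF$ and $\cL$ are closed under $\Theta$ and under taking subwords. A subword of $u^\infty$ that is not in $\cF$ has length greater than $2|u|$. By the theorem of Fine and Wilf, its least period is $|u|$. Thus a word of $\cL\setminus\cF$ determines its periodic extension.

An \emph{obstruction} is a subword of some $\theta W_i$ which is not in $\cL$, but whose proper subwords all are. No occurrence of an obstruction properly contains another.

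\begin{lem}\label{L:sparse}
A given position in a word lies in at most four occurrences of a given obstruction $z$.
\end{lem}

\begin{proof}
It suffices to show that the least period $p$ of $z$ is at least $|z|/3$. Suppose not, and let $u$ be the prefix of length $p$. Deleting the last letter of $z$ leaves a word $z^-\in\cL$ that begins with $u^3$ and has least period $p$. If $z^-\in\cF$, then $u^3\in\cF$, and so $z\in\cL$. If $z^-\notin\cF$, its periodic extension contains $z$, and again $z\in\cL$. Both cases are impossible.
\end{proof}

Let $Z$ consist of the first and last obstruction of each $W_i\notin\cL$, together with their images under $\Theta$. Its cardinality is bounded. Cut each $W_i$ at both ends of every occurrence of a word of $Z$. Call the resulting subwords \emph{blocks}, and write $\widehat W_i$ for the sequence of blocks. This construction commutes with $\Theta$, and a frozen word has at most one block.

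\begin{lem}\label{L:junction}
For each relation $W=UV$ we can write
\[
\widehat W=AJB,\qquad\widehat U\widehat V=AJ'B,
\]
where $J$ and $J'$ are bounded sequences of blocks that spell the same word. Each block in $J$ or $J'$ is a product of at most four words of $\cL$.
\end{lem}

\begin{proof}
Let $I$ be the interval of $W$ from the start of the last obstruction of $U$ to the end of the first obstruction of $V$. If $U$ or $V$ has no obstruction, include all of it in $I$. Every obstruction crossing the junction of $U$ and $V$ lies in $I$. So the two sets of cuts agree outside $I$, and both contain its endpoints.

The interval $I$ splits into at most four words of $\cL$: a letter, the rest of $U$, a prefix of $V$, and a letter. An obstruction meeting $I$ must contain one of the five division points. By Lemma~\ref{L:sparse}, at most $20|Z|$ occurrences of words of $Z$ meet $I$.
\end{proof}

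Let $\cB$ consist of the frozen blocks, the blocks in all the sequences $J,J'$, and their images under $\Theta$. Regard $A_1=A_0\sqcup\cB$ as an abstract alphabet, in which each letter has a source and a target and on which $\Theta$ acts. Consider the tuples $(X_i)$ of words over $A_1$, with the same endpoints as the $W_i$, such that:
\begin{itemize}
\item $X_i=\widehat W_i$ if $W_i$ is frozen;
\item $X_i=\theta X_j$ for each relation $W_i=\theta W_j$;
\item for each relation $W_i=W_jW_l$, with its sequences $J,J'$, there are words $A,B$ with $X_i=AJB$ and $X_jX_l=AJ'B$.
\end{itemize}
The values of any such tuple satisfy the relations in $\cG$. One such tuple is obtained from $(\widehat W_i)$ by replacing each block $b\notin\cB$ by $\nu([b])$. It has the original values, so it passes the test.

Up to renaming letters, there are only boundedly many possibilities for $A_1$ and the three conditions. Applied to $(X_i)$, the test becomes a conjunction of side conditions on words in boundedly many parameters, namely its constants and the braids $\phi([b])$ for $b\in A_1$. By Lemma~\ref{L:select}, some tuple $(X_i)$ of \emph{bounded length} satisfies the three conditions and passes the test. Fix this tuple.

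\subsection{Shortening periodic words}

We now change the values of the letters in $\cB$. The method is the classical one for bounding exponents of periodicity by linear equations, due to Bulitko and used in Makanin's algorithm.

Let $\cW$ consist of $\cB$, the words spelled by initial segments of the sequences $J,J'$, and their images under $\Theta$. It has bounded cardinality. Factor each of its words into boundedly many words of $\cL$. Let $\mathcal P$ be the $\Theta$-invariant set generated by the periodic extensions of those factors that are not in $\cF$. It too has bounded cardinality.

A \emph{run} of $W\in\cW$ is a maximal interval which spells a subword of a member of $\mathcal P$ and does not spell a word of $\cF$. Any overlap of two distinct runs is in $\cF$, since otherwise they would have a common periodic extension. Runs are not nested, so they are ordered from left to right.

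There are boundedly many runs. Indeed, each contains a division point of the chosen factorization. Runs belonging to the same member of $\mathcal P$, of period $p$, have length greater than $2p$ and overlap in fewer than $p$ letters. So at most two of them contain a given point.

Assign an integer $t_\rho$ to each run $\rho$ of each word in $\cW$. At a position of $\rho$ in $W$, let $W'$ be the preceding prefix and $u$ the period read from that position. The element $\delta_\rho=[W'][u][W']^{-1}$ does not depend on the position. If $\rho_1<\dots<\rho_s$ are the runs of $W$, put
\[
W(t)=\delta_{\rho_1}^{t_{\rho_1}}\cdots\delta_{\rho_s}^{t_{\rho_s}}[W].
\]
This is the value obtained by inserting $t_\rho$ extra periods in each run, at any positions taken in order. Negative $t_\rho$ are allowed.

Impose the equations $t_{\theta\rho}=t_\rho$. For each identity $W=UV$ in $\cW$ and each run $\rho$ of $W$, impose also
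\[
t_\rho=t_{\rho\cap U}+t_{\rho\cap V}.
\]
Each of these intersections is either a run or a word of $\cF$; in the latter case its term is zero. We obtain a system $Mt=0$ of bounded size with bounded entries.

If $Mt=0$, then $(\theta W)(t)=\theta(W(t))$ and $W(t)=U(t)V(t)$. For the second identity, only the order of the factors $\delta_\rho$ needs checking. Suppose that $\rho\cap U$ and $\rho'\cap V$ are runs. If $\rho'<\rho$, then $\rho'$ would contain $\rho\cap U$, which is not in $\cF$. Hence $\rho\leqslant\rho'$, as required.

Substitute $b(t)$ for each $b\in\cB$ in the words $X_i$. When $Mt=0$, each $J$ has the same value as its $J'$, so the result satisfies the relations in $\cG$. Frozen words have no runs and keep their values.

For a run $\rho$ of period $p$, put $e_\rho=\lfloor|\rho|/p\rfloor$. Inserting periods at the left ends of the runs gives
\begin{equation}\label{E:runs}
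W(t)=f_0\,[u_1]^{e_{\rho_1}+t_{\rho_1}}f_1\cdots[u_s]^{e_{\rho_s}+t_{\rho_s}}f_s.
\end{equation}
Here each $f_j$ is a bounded product of values of words in $\cF$. It is made of a partial period, and either a gap outside the runs or the inverse of an overlap.

The matrix $M$ splits according to the $\Theta$-orbits in $\mathcal P$. Fix one orbit, with period $p$, and let $\mu\geqslant3p$ be the largest length of a subword of its members that lies in $\cF$. The lengths of the runs satisfy the corresponding equations up to an error of $2\mu$. So the corresponding entries of $Me$ are $O(\mu/p)$. By Lemma~\ref{L:linear}, there is $t^0\in\ker M$ with $e_\rho+t^0_\rho=O(\mu/p)$ on each orbit. Since $u^{\lfloor\mu/p\rfloor-1}\in\cF$ for every rotation $u$ of the period, \eqref{E:runs} shows that $W(t^0)$ is a bounded product of values of words in $\cF$.

Finally, consider $t=t^0+t'$ with $t'\in\ker M$. The test is passed for $t'=-t^0$. Apply Lemma~\ref{L:select} to the family indexed by $t'$. Its parameters are the constants of the test and the images of the elements of $A_0$, the $f_j$, the $[u_j]$ and the $[u_j]^{e_{\rho_j}+t^0_{\rho_j}}$. We conclude that the test is passed for some bounded $t'$. This proves Proposition~\ref{P:words}.\qed

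\subsection{Back to the curve graph}

\begin{proof}[Proof of Proposition~\ref{P:short}]
Add to the $g_i$ the identity, which is frozen, the prefixes of the relators, and all inverses. We may then assume that each relation has the form $g_ig_j=g_l$.

Apply Proposition~\ref{P:paths}. Each path in $\Omega$ defines a word over $\cG$. Take the words of the $\omega(g_i)$, of the paths in part (ii) of that proposition, and of their partial products. They satisfy relations as in Proposition~\ref{P:words}. Freeze all the central paths $C_1,C_2,C_3$, and the $\omega(g_i)$ with $i$ frozen.

An element $\gamma_i\in\cG$ with the same endpoints as $\omega(g_i)$ is the class of $(z_0,g_iu_iz_0)$ for a unique $u_i\in N$. Choose representatives of $\Omega/N$, including $z_0$. They give a homomorphism $\kappa\colon\cG\to N$, with $\kappa(uz,u'z')=u^{-1}u'$ for representatives $z,z'$. Then
\[
u_i=g_i^{-1}\,\kappa(\gamma_i)\,\kappa([\omega(g_i)])^{-1}g_i,
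\]
so the test on $(u_i)$ is a test on $(\gamma_i)$.

Now apply Proposition~\ref{P:words}. In each triangle, the new values of $\overline{P_2}$ and $P_2$ cancel, and $[C_1][C_2]=[C_3]$ is unchanged. Hence $(g_iu_i)(g_ju_j)$ and $g_lu_l$ agree on $z_0$. They also agree modulo $N$, so they are equal.

An element of $A_0$, or the value of a word in $\cF$, is the class of a pair of vertices. The projections of this pair are either at bounded distance in $X$, or both near one translate of a geodesic used to define $\widehat X$. In both cases they are at bounded distance in $\widehat X$. This gives (iii).
\end{proof}

\section{Proofs of Theorems~\ref{T:level} and~\ref{T:main}}\label{S:main}

We prove Theorem~\ref{T:level} by induction on $k$, for all $n$, $r$ and systems at once. Candidate solutions can be checked in polynomial time, using the word problem. So it is enough to compute a list of candidates of length $O(\ell)$ that contains a solution.

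Fix an input for which a $(k,r)$-reduced solution exists. A braid is called \emph{known} if it belongs to a list of words of length $O(\ell)$ computed from the input in polynomial time. The procedure computing the list must depend only on $n,k,r$ and the system, and not on the solution. Bounded braids and coefficients are known. So is anything obtained from known braids by a bounded number of products, inversions, and applications of Section~\ref{S:cable} and Lemma~\ref{L:prefix}.

\subsection{Reduced solutions, and the case $k=2$}

By Lemma~\ref{L:select}, unknowns that occur in no equation can be given bounded values, and we treat them as coefficients.

Consider an equation $y_1^{\varepsilon_1}\cdots y_s^{\varepsilon_s}=1$, with prefixes $g_j$ and multicurve $\alpha$. Attach to its $j$-th letter the multicurve $g_j^{-1}\alpha$ if $\varepsilon_j=1$, and $g_{j-1}^{-1}\alpha$ if $\varepsilon_j=-1$. For a letter $y$ occurring in the equations, let $\cM(y)$ be the set of all multicurves attached to it.

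If $\beta\in\cM(y)$, then $\beta$ and $y\beta$ lie in $\cM_r$. The group $H_y=\bigcap_{\beta\in\cM(y)}H_\beta$ has finite index in the joint stabilizer of these multicurves. Hence
\[
y=b_y\,y',\qquad b_y\text{ bounded},\quad y'\in H_y.
\]
Moving the $b_y$ to the right rewrites the equation formally as
\begin{equation}\label{E:std}
\Big(\prod_j e_j\,(y_j')^{\varepsilon_j}e_j^{-1}\Big)\,e=1.
\end{equation}
Here $e$ and the $e_j$ are bounded, and $e_j$ carries the multicurve attached to the $j$-th letter to $\alpha$. Thus every factor of the product lies in $H_\alpha$, and so does $e$.

If $k=2$, then $H_\alpha=T_\alpha$. Choose a basis of each $H_y$. The equations \eqref{E:std} become an integer linear system $Mt=v$, with $M$ bounded and $\|v\|=O(\ell)$. Lemma~\ref{L:linear} gives a solution $t^0$ of norm $O(\ell)$. By Lemma~\ref{L:select}, the side conditions hold at $t^0+t'$ for some bounded $t'\in\ker M$. Trying all choices of the bounded data and all vectors of norm $O(\ell)$ proves Theorem~\ref{T:level} for $k=2$.

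\subsection{Relations involving known braids}

From now on $k\geqslant3$, and Theorem~\ref{T:level} is assumed for $k-1$. In this subsection we work in $B_k$, where every nonempty multicurve has level at most $k-1$.

\begin{lem}\label{L:overlap}
For every $D$ there is $R$, depending only on $D$ and $k$, with the following property. Let $c,c'\in N$ be known and of bounded displacement, with $\|c\|\geqslant R$. Then every $h\in N$ with $\|h\|\leqslant D$ and $\|c^{-1}hc'\|\leqslant D$ is known.
\end{lem}

\begin{proof}
Each element of $N$ of displacement at most $D$ is a product $e_1y_1\cdots e_sy_s$ of elements of $N$, where $y_i$ fixes a curve $v_i$. The data $s,e_i,v_i$ lie in a finite set depending only on $D$ and $k$. Let $S$ be the set of all products with such data, where now $y_i$ is any element of $B_k$ fixing $v_i$. Displacements in $S$ are bounded in terms of $D$ and $k$. Put
\[
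\Lambda=\{h\in S\mid c^{-1}hc'\in S\}.
\]
For $h_1,h_2\in\Lambda$, the element $h_1h_2^{-1}$ moves both $o$ and $co$ by an amount bounded in terms of $D$ and $k$. By acylindricity, there are $R$ and $M$ such that $\Lambda$ has at most $M$ classes modulo the center when $\|c\|\geqslant R$.

Suppose that we have found $h_1,\dots,h_j\in\Lambda$, and that an element $h$ as in the statement lies in none of their classes. Write $h$ and $h'=c^{-1}hc'$ as products of the above form. Write $c$ and $c'$ as bounded products of known elliptic elements. Fill the loop $hc'h'^{-1}c^{-1}$ using Lemma~\ref{L:fill}.

Take as unknowns the $y_i$ and the new edges. Impose the relations of the triangles, and equations saying that $y_i$ commutes with the Dehn twist about $v_i$. For each $i\leqslant j$, add an inequation $[hh_i^{-1},\sigma]\neq1$, for a suitable Artin generator $\sigma$. This system has bounded size, known coefficients, and a $(k-1,r')$-reduced solution with $r'$ bounded. Each of its solutions gives a new class of $\Lambda$.

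Run the algorithm for level $k-1$ on all systems of this form, and check the outputs. This finds a new class. After at most $M$ rounds we have the class of every $h$ in the statement, and all lengths are still $O(\ell)$. We recover $h$ from its class by making the exponent sum zero.
\end{proof}

\begin{prop}\label{P:known}
Consider a loop in $N$ of bounded length, each edge of which is known or elliptic. It has a filling of bounded size in which every cell either has only known edges, or has vertices that share a short curve.
\end{prop}

\begin{proof}
The loop defines a geodesic polygon in $X$. For the known sides, use translates of the geodesics of Lemma~\ref{L:prefix}, with their elements $p_i$. By tree approximation \cite[Chapter 2]{GH}, the polygon maps to a finite metric tree, each side monotonically onto a segment, with bounded additive error in distances. Subdivide the tree at its branch points and at the images of the corners. It then has boundedly many edges.

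Choose $D$ large compared with this error and with the bound in Lemma~\ref{L:prefix}, and take $R$ from Lemma~\ref{L:overlap}. Fix a constant much larger than $R$, $D$ and the lengths of the elliptic sides. Call an edge of the tree \emph{long} if its length exceeds this constant. Only known sides cross long edges.

Subdivide the known edges of the loop at elements $p_i$ corresponding to the ends of the long edges that they cross. This uses cells with known edges. The loop now has one known edge for each crossing of a long edge. Its other edges have bounded displacement, and are known or elliptic.

If there are crossings, they form a closed path in the tree obtained by collapsing the edges that are not long. So two successive crossings traverse the same long edge in opposite directions. Say that they run from $a$ to $b$ and from $b'$ to $a'$. Then $h=b^{-1}b'$ has displacement at most $D$.

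Move equally far from $b$ and $b'$ along these two crossings, by a bounded distance somewhat larger than $R$. We reach elements $bc$ and $b'c'$, where $c,c'$ are known, $\|c\|\geqslant R$ and $\|c^{-1}hc'\|\leqslant D$. By Lemma~\ref{L:overlap}, $h$ is known. Hence $a^{-1}a'$ is known as well, and it has bounded displacement.

Add edges from $b$ to $b'$ and from $a$ to $a'$. They divide the loop into a quadrilateral with known edges, a loop with no crossings, and a loop with two fewer crossings. Repeat this until only loops without crossings remain. In these, replace each known edge by a bounded product of known elliptic edges, and apply Lemma~\ref{L:fill}.
\end{proof}

\subsection{Lowering the level}

\begin{proof}[Proof of Theorem~\ref{T:level}]
We return to the reduced solution of our system $\cE$ in $B_n$. In this proof, $Y$ always denotes a component with exactly $k$ holes. For $\beta$ of level at most $k$, write
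\[
H_\beta=K_\beta\times\prod_YN_Y,
\]
where $K_\beta$ collects $T_\beta$ and the factors of the smaller components.

\smallskip
\emph{Step 1: shortening.} Consider the pairs $(y,Y)$, where $Y$ is a component of some $\beta\in\cM(y)$. Call a pair \emph{free} if $y$ is an unknown and $Y$ is a component of every multicurve in $\cM(y)$.

Suppose that $y$ is an unknown and $(y,Y)$ is not free. Some $\beta'\in\cM(y)$ does not have $Y$ as a component. Since $\beta'$ has level at most $k$, it must cut $Y$ essentially. Its subsurface projection is a nonempty bounded set of curves in $Y$, preserved by $y'_Y$. Thus $y'_Y$ is elliptic, and $y_Y$ has bounded displacement.

Each equation, together with a component $Y$ of its multicurve, gives a relation in $G$ among the elements $y_Y$. Freeze all pairs that are not free. For the coefficients, use the geodesics of Lemma~\ref{L:prefix}. Apply Proposition~\ref{P:short}, and replace each unknown $y$ by
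\[
y\prod_{(y,Y)\text{ free}}\iota_Y(u_{y,Y}).
\]
The side conditions of $\cE$ form a test on the $u_{y,Y}$, so they can be preserved. The new value of the left side of an equation lies in $\prod_YN_Y\subset H_\alpha$, and its coordinates are trivial by Proposition~\ref{P:short}(ii). So we still have a solution, with the same $b_y$ and the same equations \eqref{E:std}.

For each free pair, $y'_Y$ now moves $o$ a bounded distance in $\widehat X$. Consider an edge of $\widehat X$ from $gv_i$ to $gv_j$, on a translate of the geodesic of a coefficient. Write $g=hb$, with $h\in N$ and $b$ bounded. The two ends of the edge are short at $hbp_ib^{-1}$ and $hbp_jb^{-1}$, which differ by a known element of $N$. All other edges of $\widehat X$ have bounded length in $X$. Hence $y'_Y$ is a bounded product of known elements and elliptic elements of $N$.

\smallskip
\emph{Step 2: a new system.} For each unknown $y$, write
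\[
y'=\Big(\prod_{(y,Y)\text{ free}}\iota_Y(y'_Y)\Big)\,y^\flat,\qquad y^\flat\in H_y.
\]
We introduce the following new unknowns:
\begin{itemize}
\item the images under $\iota_Y$ of the elliptic factors from Step 1;
\item the elements $y^\flat$;
\item for each $\beta\in\cM(y)$, the coordinates of $y^\flat$ in $K_\beta\times\prod_YN_Y$.
\end{itemize}
Each $N_Y$-coordinate of $y^\flat$ is elliptic or trivial. All known elements that occur become coefficients. Each old unknown is now a word of bounded length in the new letters.

Expand \eqref{E:std} in these letters, splitting the old coefficients and $e$ into their known coordinates. It becomes a relation $\zeta_1\cdots\zeta_t=1$ of bounded length. Each $\zeta_j$ is the conjugate of a new letter or its inverse by a bounded braid, and lies in one direct factor $K_\alpha$ or $N_Y$ of $H_\alpha$. Those in $N_Y\cong N$ are known or elliptic. For each direct factor, the product of the $\zeta_j$ that belong to it is trivial. For each $N_Y$, fill the corresponding loop by Proposition~\ref{P:known}. The new edges, mapped by $\iota_Y$, give further coefficients if they are known, and further unknowns otherwise.

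Let $\cE'$ consist of:
\begin{itemize}
\item[(a)] the equations expressing each $y^\flat$ as the product of its coordinates, for each $\beta\in\cM(y)$;
\item[(b)] for each old equation, the equation saying that the product of its $\zeta_j\in K_\alpha$ is trivial;
\item[(c)] the equations of those cells of the fillings whose vertices share a short curve;
\item[(d)] for each old equation and each unknown $\zeta_j$ in it, equations saying that $\zeta_j$ commutes with the unknown $\zeta_i$ from the other direct factors, and with fixed finite generating sets of those factors;
\item[(e)] the side conditions of $\cE$, rewritten in the new letters.
\end{itemize}

With these coefficients, every solution of $\cE'$ gives a solution of $\cE$. Indeed, (a) justifies the expansion of \eqref{E:std}. By (d), any two $\zeta_j$ assigned to different factors commute, since a known $\zeta_j$ is a product of generators of its factor. So $\zeta_1\cdots\zeta_t$ can be rearranged factor by factor. Each resulting product is trivial, by (b), by (c), and by the relations of the cells with known edges, which involve no unknowns.

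\smallskip
\emph{Step 3: the new solution has lower level.} Consider an equation of type (a), (b), (c) or (d), evaluated at the solution just constructed. Up to right multiplication by bounded braids, its prefixes lie in one group $H_\beta$, with $\beta$ bounded and of level at most $k$. For each $Y$, their $N_Y$-coordinates share a short curve. In (c) this is the defining property of the cell. In the other cases these coordinates take only the value $1$ and at most one other, elliptic, value.

Add one such curve in each $Y$ to $\beta$. The resulting multicurve $\beta^+$ has level at most $k-1$, and $g^{-1}\beta^+$ is bounded for each prefix $g$. Therefore $\cE'$ has a $(k-1,r')$-reduced solution, with $r'$ bounded.

\smallskip
\emph{Step 4: the algorithm.} There are boundedly many possibilities for $\cE'$ and for the words expressing the old unknowns in the new letters. The coefficients of $\cE'$ are known, so there are polynomially many possibilities for them, all of length $O(\ell)$. For every choice, run the algorithm for level $k-1$, stopping at its polynomial time bound. Substitute each output of length $O(\ell)$ in $\cE$, and check it. By Steps 2 and 3, at least one choice gives a solution.
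\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Every solution is $(n,0)$-reduced, using the empty multicurve. Run the algorithm of Theorem~\ref{T:level} with $k=n$. If it produces no solution within its time bound, then none exists.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
Each of the four problems is a fixed system of equations. Membership in a subgroup of finite index is a finite disjunction of congruences. For $n\geqslant3$, a word is trivial modulo the center exactly when it commutes with every $\sigma_i$, and it is nontrivial exactly when one of these commutators is nontrivial. So each case reduces to finitely many applications of Theorem~\ref{T:main}.
\end{proof}

\begin{qu}
Does Theorem~\ref{T:main} hold for the mapping class group of every surface of finite type? The proof uses three features of braid groups: linearity, the direct product in Section~\ref{S:cable}, and Cumplido's algorithm.
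\end{qu}

\end{document}
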